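\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}

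\title{Finite generation of Grothendieck groups for noncommutative arithmetic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Grothendieck group $G_0$ of a finitely generated noetherian PI ring of dimension at most two is finitely generated. This extends to noncommutative rings a theorem of Bloch and Kato--Saito, and gives Bass's conjecture for $K_0$ of Severi--Brauer schemes over regular arithmetic surfaces. There is no restriction on the index or the characteristic.
\end{abstract}

\maketitle

\section{Introduction}

Bass's conjecture \cite[\S 9.1]{Bas} predicts that the $K$-groups of a regular scheme of finite type over $\bZ$ are finitely generated. For $K_0$ in dimension one, this is the finiteness of the class number. In dimension two it follows from the Mordell--Weil theorem, in the form given by Roquette \cite{Roq}, and the class field theory of Bloch \cite{Blo} and Kato--Saito \cite{KS}.

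In dimension one there is also a noncommutative version, supplied by the Jordan--Zassenhaus theorem. The purpose of this paper is to prove the noncommutative version in dimension two. We write $G_0$ for the Grothendieck group of finitely generated right modules.

\begin{theorem}\label{thm:main}
Let $\Lambda$ be a right noetherian PI ring which is finitely generated as a ring and has classical Krull dimension at most two. Then $G_0(\Lambda)$ is finitely generated. In particular, if $\Lambda$ has finite global dimension, then $K_0(\Lambda)$ is finitely generated.
\end{theorem}

The theorem applies to any algebra which is a finite module over a finitely generated commutative ring of dimension at most two. One cannot expect it for $K_0$ of singular rings, since $\Pic \bF_p[t^2,t^3,x]$ is not finitely generated. It also has consequences for commutative objects, the first of which is a case of Bass's conjecture as usually stated.

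\begin{corollary}\label{cor:main}
\leavevmode
\begin{enumerate}
\item Let $X$ be a regular separated scheme of finite type over $\bZ$ with $\dim X\leq 2$. Then $K_0(Y)$ is finitely generated for every Severi--Brauer scheme $Y\to X$.
\item Let $\mathcal X$ be a Deligne--Mumford stack of finite type over $\bZ$, with separated diagonal and $\dim \mathcal X\leq 2$. For every coherent $\cO_{\mathcal X}$-algebra $\mathcal A$, the Grothendieck group of coherent $\mathcal A$-modules is finitely generated.
\end{enumerate}
\end{corollary}

The difficulty lies in codimension one. An order in a central simple algebra $A$ has a divisor class group, in which the principal divisors are those of reduced norms. It maps to the Picard group of the centre, and the kernel measures the functions which have the divisor of a reduced norm locally but not globally. In dimension one this kernel is controlled by the Hasse--Schilling norm theorem. Our substitute is the following.

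\begin{theorem}\label{thm:norms}
Let $U$ be a normal integral two-dimensional scheme of finite type over $\bZ$, with function field $K$, and let $A$ be a central simple $K$-algebra. Then $\Nrd A^\times$ has finite index in
\[
\cN_U=\{\lambda\in K^\times \mid \ord_\fp\lambda\in\ord_\fp(\Nrd A^\times)\text{ for every prime divisor }\fp\text{ of }U\}.
\]
\end{theorem}

Earlier work on this kernel rests on the theorem of Merkurjev and Suslin \cite{MS} that $K^\times/\Nrd A^\times$ embeds in degree three Galois cohomology when the index of $A$ is square-free. Kato's Hasse principle \cite{Kat} can then be applied. See Salberger \cite{Sal} for class groups of orders, Frossard \cite{Fro} for zero-cycles on Severi--Brauer fibrations, and Chernousov, Rapinchuk and Rapinchuk \cite{CRR}. The last authors conjecture that the global-to-local map in Galois cohomology has finite fibres for semisimple groups over such fields $K$ \cite[Conjecture B]{CRR}. They prove this for $\SL_1(A)$ when the degree is square-free and invertible in $K$. Theorem~\ref{thm:norms} gives it for every $\SL_1(A)$. For general index, the closest result we know is that of Parimala, Preeti and Suresh \cite{PPS}. They describe reduced norms over function fields of curves over local fields, when the index is prime to the residue characteristic. The corresponding question over global fields is raised in \cite{PS}.

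Our proof uses cohomology only for algebras of prime index. We view $K$ as the function field of a curve over a global field, and first show that the reduced norm is surjective if $A$ splits at every place of that field. This is an induction on the number of symbols, modelled on Suslin's proof of surjectivity over fields of cohomological dimension two \cite{Sus}. The individual symbols need not split at every place. To deal with this, we prove a moving lemma which writes a function, modulo reduced norms, as a product of norms from fields where they do. It perturbs the constant term of a polynomial, as in the classical proof of the Hasse--Schilling theorem (see \cite[\S 33]{Rei}). For general $A$, the hypotheses of the same lemma hold on a subgroup of finite index in $\cN_U$. This follows from the Jordan--Zassenhaus theorem along the ramification curve, and from a compactness argument at the bad places.

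\begin{example}
Let $\zeta$ be a primitive $n$-th root of unity and $f,g\in\bZ[\zeta][x]$. Theorem~\ref{thm:main} applies to
\[
\bZ[\zeta][x]\langle u,w\rangle/(u^n-f,\ w^n-g,\ wu-\zeta uw).
\]
For $n=9$, the generic fibre can have index $9$ and the ramification above $3$ can be wild. The theorem also applies to the quotient of the second Weyl algebra over $\bF_p$ by relations $\partial_i^p=f_i(x_1^p,x_2^p)$, $i=1,2$. This is an Azumaya algebra of degree $p^2$ on the affine plane.
\end{example}

\begin{notation}
Throughout, $K$ is the function field of a two-dimensional integral scheme of finite type over $\bZ$, and $k\subset K$ is a global field over which $K$ has transcendence degree one. We let $C$ be the regular projective curve over $k$ with function field $K$. It need not be smooth or geometrically integral. For a closed point $P\in C$, the completion of $K$ is $K_P$.

For a place $v$ of $k$, the extension $k_v/k$ is separable, so $C_v=C\times_k k_v$ is regular. Its total ring of fractions $K_v$ is a finite product of fields, and statements about $K_v$ are to be read one factor at a time. We use the same notation for finite extensions of $K$, keeping $k$ fixed.

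A Brauer class is \emph{unramified} at a discrete valuation if it comes from an Azumaya algebra over the valuation ring. Unramified field extensions have separable residue extensions.
\end{notation}

\section{Reduced norms and Hasse principles}

We begin by collecting the known results that we need. For a Brauer class $\alpha$ over a field, let $N(\alpha)$ be the group of non-zero reduced norms from any algebra representing $\alpha$. It is generated by the norms from the finite splitting fields of $\alpha$ \cite[\S 2.6]{GS}. Hence, for every finite extension $L/K$,
\begin{equation}\label{eq:transfer}
N_{L/K}\,N(\alpha_L)\subseteq N(\alpha).
\end{equation}

\begin{theorem}\label{thm:known}
Let $\ell$ be a prime, possibly equal to the characteristic.
\begin{enumerate}
\item If $\alpha\in\Br K$ has index $\ell$, then $\lambda\in N(\alpha)$ if and only if $(\lambda)\cup\alpha=0$ in $H^3(K,\bZ/\ell(2))$.
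\item The map $H^3(K,\bZ/\ell(2))\to\prod_v H^3(K_v,\bZ/\ell(2))$ is injective.
\end{enumerate}
\end{theorem}

Part (1) is \cite[Theorem 12.2]{MS}, and is due to Gille \cite{Gil} when $\ell$ is the characteristic. Part (2) is Kato's Hasse principle \cite[Theorems 0.7 and 0.8]{Kat}. In positive characteristic, Kato's result says that a class with no residues on a smooth projective surface is zero. This implies (2). Indeed, a class which dies over every $K_v$ has no residues along vertical curves, and its residues along horizontal curves are Brauer classes of global fields which vanish at every place.

\begin{definition}
A class $\alpha\in\Br K$ is \emph{locally trivial} if it vanishes over $K_v$ for every place $v$ of $k$. For any $\gamma\in\Br K$, let $N^{\mathrm{lt}}(\gamma)\subseteq K^\times$ be the subgroup generated by the norms from those finite extensions of $K$ over which $\gamma$ is locally trivial.
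\end{definition}

Local triviality is preserved by finite extensions of $K$. Theorem~\ref{thm:known} gives the following at once.

\begin{corollary}\label{cor:prime}
If $\alpha$ is locally trivial and its index divides a prime, then $N(\alpha)=K^\times$.
\end{corollary}

We will also need a test for local triviality. Let $L$ be a function field in one variable over a local field $F$. A discrete valuation of $L$ is \emph{horizontal} if it is trivial on $F$, and \emph{vertical} if $F$ is non-archimedean and it extends the valuation of $F$ up to scaling.

\begin{theorem}\label{thm:test}
Let $\gamma\in\Br L$. Then $\gamma=0$ in each of the following cases.
\begin{enumerate}
\item $F$ is non-archimedean, and $\gamma$ is unramified at all horizontal and vertical valuations.
\item $F=\mathbb R$, and $\gamma$ vanishes at all but finitely many real points of a model of $L$.
\item $F=\mathbb C$.
\end{enumerate}
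\end{theorem}

In case (1), the class extends to a regular proper model over the integers of $F$, and such a model has trivial Brauer group \cite[\S\S 2--3]{Gro}. Cases (2) and (3) are the theorems of Witt \cite{Wit} and Tsen.

\section{Tame classes}

In this section, we choose $k$ so that all wild ramification of a given class is vertical, and record some consequences.

\begin{definition}
A class $\alpha\in\Br K$ is \emph{tame} if, for every closed point $P\in C$, it is split by an unramified extension of $K_P$.
\end{definition}

Classes whose order is invertible in $K$ are tame. If $\alpha$ is tame, then it is also split by an unramified extension of the completion at each closed point of each $C_v$.

\begin{proposition}\label{prop:tame}
Given $\alpha\in\Br K$, we may choose $k$ so that $\alpha$ is tame.
\end{proposition}

\begin{proof}
We may assume that $K$ has characteristic $p$ and that $\alpha$ is $p$-primary. By Albert's theorem \cite[Chapter VII]{Alb}, $\alpha$ is the class of a cyclic algebra $[a,b)$. Here $b\in K^\times$, and $a=(a_0,\ldots,a_{s-1})$ is a Witt vector defining a cyclic extension $K'/K$. Choose $\theta\in K'$ of trace one and write
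\[
N_{K'/K}(1+T\theta)=1+T+\sum_{j\geq2}c_jT^j.
\]
Let $X$ be a smooth projective model of $K$. Let $D\subset X$ be a non-empty reduced curve outside which the $a_i$ and $c_j$ are regular and $b$ is a unit. Let $c$ bound the orders of the poles of the $a_i$ and $c_j$, and fix $m>cp^{s-1}$.

By Bertini's theorem over finite fields \cite{Poo}, there is an ample curve $H$ which meets $D$ transversally at smooth points of $D$, and such that $|H-mD|$ is non-empty. Thus there is a non-constant function $t$ with $\dv t\geq mD-H$. We take $k=\bF_p(t)$.

Let $w$ be the valuation of a closed point $P\in C$, so that $w(t)=0$. If the centre of $w$ on $X$ is not contained in $D$, then $\alpha$ is unramified at $P$. Otherwise, let $x,y$ be local equations for $D,H$ at the centre. Then $w(y)\geq m\,w(x)>0$, so the centre is a point of $D\cap H$. Its completed local ring is $\kappa[[x,y]]$ with $\kappa$ finite, and we obtain a homomorphism $\kappa[[x,y]][x^{-1}]\to K_P$.

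Let $a^0,b^0$ be obtained from $a,b$ by setting $y=0$. Then $w(b/b^0-1)>c\,w(x)$, so by Hensel's lemma $b/b^0$ is a value over $K_P$ of the norm polynomial above. The components of the Witt vector $a-a^0$ are integer polynomials of degree at most $p^{s-1}$ in the $a_i$ and $a_i^0$, which vanish when $a=a^0$. They therefore have positive valuation, so $a$ and $a^0$ define the same extension of $K_P$. Hence $\alpha=[a^0,b^0)$ over $K_P$. This class comes from the local field $\kappa((x))$, so it is split by a finite extension of $\kappa$.
\end{proof}

\begin{lemma}\label{lem:v0}
A tame class $\gamma$ vanishes over $K_v$ for infinitely many places $v$.
\end{lemma}

\begin{proof}
For each of the finitely many points $P$ at which $\gamma$ ramifies, choose an \'etale neighbourhood $(C',P')\to(C,P)$ whose function field splits $\gamma$. After discarding finitely many places, we can spread $C$ out to a projective model $\cC$ on which $\gamma$ is Azumaya away from the closures of the points $P$. We can also arrange that each $C'$ extends to an \'etale $\cC$-scheme $\cC'$, and that the closures of $P$ and $P'$ are the spectra of the corresponding rings of integers.

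By Chebotarev's theorem, there are infinitely many remaining finite places $v$ such that, for every $P$, the places of $k(P)$ above $v$ split completely in $k(P')$. Consider a horizontal or vertical valuation of $K_v$. If its centre on $\cC$ lies on the closure of some $P$, then its residue point lifts to $\cC'$, so its completion splits $\gamma$ by Hensel's lemma. Otherwise $\gamma$ is unramified there. Now apply Theorem~\ref{thm:test}.
\end{proof}

\begin{lemma}\label{lem:cdvf}
Let $A$ be a central simple algebra over a complete discretely valued field, split by an unramified extension.
\begin{enumerate}
\item Every maximal order in $A$ contains an element of reduced trace one.
\item If the residue field is a local field, then $SK_1(A)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $A$ is a division algebra. It has an unramified maximal subfield \cite[\S 5]{JW}, which gives (1). Let $\bar A$ be the residue algebra. Its centre is a cyclic extension of the residue field, with group $G$ say. There is an exact sequence
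\[
SK_1(\bar A)\to SK_1(A)\to \hat H^{-1}(G,\Nrd\bar A^\times),
\]
for which see \cite{Pla}, \cite{HW}. If the residue field is non-archimedean, then $SK_1(\bar A)=0$ and the reduced norm of $\bar A$ is surjective, so (2) follows from Hilbert's Theorem 90. If it is archimedean, then $A$ has degree at most two and (2) is classical.
\end{proof}

\section{Perturbing a splitting field}

Our next goal is to show that functions sufficiently close to $1$ lie in $N^{\mathrm{lt}}(\gamma)$. The following data specify where closeness is required.

\begin{definition}
A \emph{frame} for a tame class $\gamma$ consists of the following.
\begin{enumerate}
\item A finite separable splitting field $M$ of $\gamma$, and a closed point $Z\in C$. We require $M$ to have a generator whose minimal polynomial $\Psi$ lies in $\cO_{C,Z}[T]$ and has a simple root at $0$ modulo the maximal ideal. We put $B=\Gamma(C\setminus Z,\cO)$ and $B_v=B\otimes_kk_v$.
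\item The minimal polynomial $\Phi\in B[T]$ of a non-zero generator of $M$, and a non-zero non-unit $\delta_0\in B$ of the form $\delta_0=u_0\Phi+u_1\Phi'$ with $u_0,u_1\in B[T]$. We put $\delta=\delta_0^3$.
\item A finite set $S$ of places of $k$, containing the archimedean places and a place $v_0$ such that $\gamma$ vanishes over $K_{v_0}$. We write $\fo$ for the ring of $S$-integers.
\item A regular projective flat model $\cC$ of $C$ over $\fo$, in which the complement of the closure of $Z$ is affine, say $\Spec R$. We require that $\Phi,u_0,u_1\in R[T]$, that $\Spec R/\delta$ is finite and flat over $\fo$, and that $\gamma$ is Azumaya on $\cC\setminus\Spec R/\delta$. We put $R'=(1+\delta R)^{-1}R$.
\end{enumerate}
\end{definition}

Frames exist. To find $Z$, start with the minimal polynomial $\Psi_1$ of a non-zero generator of $M$ whose coefficients have poles at only one point of $C$. Let $h$ be a non-constant function with no other pole, which vanishes wherever the discriminant does. For large $j$, the function $\Psi_1(\Psi_1(0)h^j)/\Psi_1(0)$ is non-constant and congruent to $1$ modulo $h$. At any of its zeros $\Psi_1$ has a simple root, which we translate to $0$.

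The class $\gamma$ splits over $K_Z$. We take $\delta_0$ to be a multiple of the discriminant of $\Phi$ which vanishes wherever $\gamma$ ramifies. It can be made to vanish on any further finite subset of $C\setminus Z$. Items (3) and (4) now follow from Lemma~\ref{lem:v0} and spreading out. A frame remains a frame when $S$ is enlarged.

\begin{lemma}\label{lem:perturb}
Fix a frame for $\gamma$ and a place $v$. Let $L$ be a field generated over a factor of $K_v$ by a root $\theta$ of $\Phi+\delta\varphi$. Then $L$ splits $\gamma$ in each of the following cases.
\begin{enumerate}
\item $v\notin S$ and $\varphi\in R'$.
\item $\varphi$ is sufficiently close to $0$ in a given finite-dimensional $k_v$-subspace of $B_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w$ be a discrete valuation of $L$ which is non-negative on $R$ and on $\varphi$, and has $w(\delta_0)>0$. Then $w(\theta)\geq0$ and $w(\Phi(\theta))\geq3w(\delta_0)$. The identity
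\begin{equation}\label{eq:bezout}
\delta_0=u_0(\theta)\Phi(\theta)+u_1(\theta)\Phi'(\theta)
\end{equation}
gives $w(\Phi'(\theta))\leq w(\delta_0)$. By Hensel's lemma, $\Phi$ has a root in the completion, which therefore splits $\gamma$.

In both cases, this applies to the horizontal valuations lying over zeros of $\delta$, and $\gamma$ is unramified at the other horizontal valuations. In case (1) it also applies to the vertical valuations centred on $\Spec R/\delta$, and $\gamma$ is unramified at the other vertical valuations. So (1) follows from Theorem~\ref{thm:test}.

For (2), suppose first that $v$ is non-archimedean. It suffices to show that $M$ embeds in the completion of $L$ at every absolute value extending that of $k_v$. Choose a non-constant $f\in B$. Then $B$ is integral over $k[f]$, and $\cO_{C,Z}$ is integral over the local ring of the $f$-line at infinity. Consequently, as $|f|\to\infty$, each element of $\cO_{C,Z}$ remains bounded and each element of its maximal ideal tends to zero. Hence there is an $r$ such that Newton's method, started at $0$, gives a root of $\Psi$ whenever $|f|>r$.

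On the absolute values with $|f|\leq r$, each element of $B_v$ is bounded. So $|\varphi|$ is uniformly small, and $\theta$, $u_0(\theta)$, $u_1(\theta)$ and $\delta_0$ are uniformly bounded. Since $\Phi(\theta)=-\delta_0^3\varphi$, Equation~\eqref{eq:bezout} gives
\[
|\Phi'(\theta)|\geq c_1|\delta_0|,\qquad |\Phi(\theta)|\leq c_2|\varphi|\,|\Phi'(\theta)|^2
\]
for uniform positive constants $c_1,c_2$. For small $\varphi$, Newton's method started at $\theta$ gives a root of $\Phi$.

If $v$ is real, we apply the same estimates to the values of functions at real points of a model of $L$. They show that, at all but finitely many such points, $\Psi$ or $\Phi$ has a real root. Thus $\gamma$ vanishes at almost all real points, and Theorem~\ref{thm:test} applies. For complex $v$ there is nothing to prove.
\end{proof}

We will use the lemma through the following observation. The polynomial $\Phi+\delta\,\Phi(0)\varphi$ has constant term $\Phi(0)(1+\delta\varphi)$. Suppose this is non-zero. If $y$ is the generator of $M$ with minimal polynomial $\Phi$, then
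\begin{equation}\label{eq:constant}
1+\delta\varphi=N_{M/K}(y)^{-1}\prod_iN_{K(\theta_i)/K}(\theta_i),
\end{equation}
where the $\theta_i$ are roots of the irreducible factors of the perturbed polynomial, repeated with multiplicity. The same formula holds over $K_v$.

\section{A moving lemma and locally trivial classes}

We now show how to bring a function close to $1$ by multiplying it by a reduced norm.

\begin{proposition}\label{prop:move}
Let $\alpha,\gamma$ be tame classes. Fix a frame for $\gamma$, and suppose that $\alpha$ is unramified on $\Spec B[\delta^{-1}]$. Let $\lambda\in1+\delta R'$ satisfy
\begin{enumerate}
\item[(a)] $\ord_P\lambda\in\ord_PN(\alpha)$ for every closed point $P$ of $\Spec B$, and
\item[(b)] $\lambda\in N(\alpha_{K_v})$ for every $v\in S\setminus\{v_0\}$.
\end{enumerate}
Then $\lambda\in N(\alpha)\,N^{\mathrm{lt}}(\gamma)$.
\end{proposition}

\begin{proof}
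Let $A$ be an algebra of degree $n$ representing $\alpha$. Multiplying $\lambda$ by the $n$-th power of its denominator, we may assume that $\lambda\in1+\delta R$. Let $\Lambda$ be an $R$-order in $A$ such that $\Lambda_B=\Lambda\otimes_RB$ is maximal. By (a), there is a right ideal $E\subseteq\Lambda_B$ which is generated at each $P$ by an element $e_P$ with $\ord_P\Nrd e_P=\ord_P\lambda$. It contains $\lambda$, and agrees with $\Lambda_B$ at the zeros of $\delta$.

Let $\cH\subseteq M_2(\Lambda_B)$ consist of the matrices whose first row has entries in $E$. Then $\Nrd\cH\subseteq\lambda B$, so we can define a polynomial map $\varphi\colon\cH\to B$ of $k$-vector spaces by
\[
\Nrd(\lambda+\delta b)=\lambda\,(1+\delta\varphi(b)).
\]
If $b\in\cH\cap M_2(\Lambda)$, then $\varphi(b)\in R'$.

Fix $v\in S\setminus\{v_0\}$. We claim that $\varphi$ has a zero $b_v\in\cH\otimes_kk_v$. For a closed point $Q$ of $\Spec B_v$, we use a subscript $Q$ for completions and put
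\[
\Omega_Q=\{a\in\lambda+\delta\cH_Q\mid\Nrd a=\lambda\}.
\]
We first check that $\Omega_Q$ is non-empty. If $\delta(Q)\neq0$, then $\Lambda_Q$ is a maximal order and $E_Q=e\Lambda_Q$ for some $e$. The unit $\lambda/\Nrd e$ is a reduced norm by (b), so it equals $\Nrd e'$ for some $e'\in\Lambda_Q^\times$. Then $\mathrm{diag}(ee',1)\in\Omega_Q$. If $\delta(Q)=0$, then $\lambda+\delta\cH_Q=1+\delta M_2(\Lambda_Q)$. By Lemma~\ref{lem:cdvf}(1), there is a $\tau\in\Lambda_B$ with $\Trd\tau\equiv1\pmod\delta$. Hensel's lemma solves $\Nrd(1+\delta T\tau)=\lambda$, and then $\mathrm{diag}(1+\delta T\tau,1)\in\Omega_Q$.

By Lemma~\ref{lem:cdvf}(2), the group $\SL_2(A_Q)$ of matrices of reduced norm one is generated by its upper and lower unitriangular subgroups. Strong approximation holds for these subgroups by the Chinese remainder theorem. It follows in the usual way that $\SL_2(A\otimes_KK_v)$ is dense in the restricted product of the $\SL_2(A_Q)$. By (b), there is a matrix $a_1\in M_2(A\otimes_KK_v)$ of reduced norm $\lambda$. The set $\prod_Qa_1^{-1}\Omega_Q$ is open and non-empty in the restricted product. So some matrix over $A\otimes_KK_v$ lies in every $\Omega_Q$, which proves the claim.

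Choose finitely many elements of $\cH\cap M_2(\Lambda)$ whose $k_v$-span contains $b_v$ for each $v\in S\setminus\{v_0\}$. The ring $\fo$ is dense in $\prod_{v\in S\setminus\{v_0\}}k_v$, so some $\fo$-linear combination $b$ of these elements is as close as we like to every $b_v$. Then $\varphi(b)$ lies in $R'$, and it is close to zero at these places within a fixed finite-dimensional subspace of $B$.

Let $L$ be generated over $K$ by a root of $\Phi+\delta\,\Phi(0)\varphi(b)$. The class $\gamma$ vanishes over $L_v$ for $v\neq v_0$ by Lemma~\ref{lem:perturb}, and for $v=v_0$ by the definition of a frame. Equation~\eqref{eq:constant} now shows that $\Nrd(\lambda+\delta b)/\lambda\in N^{\mathrm{lt}}(\gamma)$.
\end{proof}

\begin{theorem}\label{thm:surjective}
If $\alpha\in\Br K$ is locally trivial, then $N(\alpha)=K^\times$. Consequently $N^{\mathrm{lt}}(\gamma)=N(\gamma)$ for every $\gamma\in\Br K$.
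\end{theorem}

\begin{proof}
The second statement follows from the first and \eqref{eq:transfer}. We prove the first for all $K$ at once.

Suppose that $\alpha$ has order $p=\operatorname{char}K$. Then it is split by $K^{1/p}$, which has degree $p^2$ over $K$. If $\lambda\notin K^p$, it follows that $\alpha$ has index dividing $p$ over $K(\lambda^{1/p})$. Since $\lambda$ is a norm from this field, Corollary~\ref{cor:prime} and \eqref{eq:transfer} give $\lambda\in N(\alpha)$. Such $\lambda$ generate $K^\times$.

Suppose next that $\alpha$ has prime order $\ell\neq\operatorname{char}K$. The group $K^\times/N(\alpha)$ is $\ell$-primary, so by \eqref{eq:transfer} we may adjoin the $\ell$-th roots of unity. By \cite{MS}, $\alpha$ is then a sum of symbols $\gamma_1+\cdots+\gamma_r$ of degree $\ell$. We argue by induction on $r$, the case $r=0$ being clear.

For each closed point $P\in C$, the residue of $\alpha$ at $P$ vanishes at all places of $k(P)$, so it is zero. The value of $\alpha$ in $\Br k(P)$ is then zero for the same reason. Thus $\alpha$ splits over every $K_P$. Choose a frame for $\gamma_r$ and let $\lambda\in K^\times$. By weak approximation, we may multiply $\lambda$ by an element of $N(\alpha)$ to make it congruent to $1$ modulo $\delta$ at each zero of $\delta$. After enlarging $S$, we have $\lambda\in1+\delta R'$. Proposition~\ref{prop:move} gives $\lambda\in N(\alpha)N^{\mathrm{lt}}(\gamma_r)$.

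By Corollary~\ref{cor:prime}, $N^{\mathrm{lt}}(\gamma_r)=N(\gamma_r)$, which is generated by norms from splitting fields $L$ of $\gamma_r$. Over such a field $\alpha$ is a locally trivial sum of $r-1$ symbols, so $N(\alpha_L)=L^\times$. Hence $\lambda\in N(\alpha)$.

Finally, suppose that $\alpha$ has order $m>1$, and let $\ell$ be a prime dividing $m$. By the cases already treated, $K^\times$ is generated by norms from splitting fields of $(m/\ell)\alpha$. The order of $\alpha$ drops over these fields, so we are done by induction on $m$.
\end{proof}

\section{Curves over local fields}

In this section, we show that hypothesis (b) of the moving lemma costs only a finite index. Let $\alpha$ be a tame class and $v$ a place of $k$. Put
\[
\cN_v=\{\lambda\in K_v^\times\mid\ord_Q\lambda\in\ord_QN(\alpha_{K_v})\text{ for every closed point }Q\in C_v\}.
\]

\begin{proposition}\label{prop:local}
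The group $\cN_v/N(\alpha_{K_v})$ is finite.
\end{proposition}

We fix a frame for $\alpha$ and work on one component $Y$ of $C_v$, replacing $K_v$ and $B_v$ by the corresponding factors. Let $D$ be the division algebra in the class $\alpha_{K_v}$, let $n$ be its degree, and let $\cD$ be a sheaf of maximal orders in $D$ on $Y$.

\begin{lemma}\label{lem:open}
If $u_i\to1$ in a finite-dimensional subspace of $B_v$, then $u_i\in\Nrd D^\times$ for large $i$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cdvf}(1), there is a section $\tau$ of $\cD$ over $\Spec B_v$ with $\Trd\tau\equiv1\pmod\delta$. The map $\varepsilon\mapsto\Nrd(1+\varepsilon\tau)$ on $B_v/\delta$ has the identity as its derivative at $0$. By the inverse function theorem, there are $\varepsilon_i\to0$ in a fixed complement to $\delta B_v$ such that, for large $i$,
\[
u_i\Nrd(1+\varepsilon_i\tau)=1+\delta\varphi_i,\qquad\varphi_i\in B_v.
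\]
Here $\varphi_i\to0$ in a fixed finite-dimensional space. By Lemma~\ref{lem:perturb}(2) and \eqref{eq:constant}, $1+\delta\varphi_i$ is a product of norms from splitting fields of $D$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
A right $\cD$-lattice $E\subset D$ is locally principal. We write $\dv E$ for the divisor given by the reduced norms of its local generators. Then $\chi(E)=\chi(\cD)-n\deg\dv E$. Fix a positive multiple $H$ of the inverse image of $Z$ with $\chi(\cD(H))>0$.

Given $\lambda\in\cN_v$, choose $E$ with $\dv E=-\dv\lambda$. Then $\chi(E(H))>0$, so $E(H)$ has a non-zero section $a$. This is invertible because $D$ is a division algebra, and $\lambda\Nrd a$ lies in $W=H^0(Y,\cO(nH))$. Thus every class in $\cN_v/\Nrd D^\times$ has a representative in $W$.

Suppose that $g_1,g_2,\ldots\in W$ represent distinct classes. After scaling by $n$-th powers of constants and passing to a subsequence, we have $g_i\to g\neq0$. Choose lattices $E_i\subseteq\cD(H)$ with $\dv E_i=\dv g_i$. The quotients $\cD(H)/E_i$ all have the same dimension, so they are $k_v$-points of a projective Quot scheme of right $\cD$-modules. By compactness, we may assume that the $E_i$ converge to a lattice $E$. The Fitting divisor of the quotient, which for $E_i$ is $n(\dv g_i+nH)$, varies algebraically on the Quot scheme. Hence $\dv E=\dv g$.

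Now restrict to $\Spec B_v$, where $E$ is a projective $\cD$-module. Let $\mathcal E$ be the universal submodule over an affine neighbourhood of $E$ in the Quot scheme. The surjection from $\mathcal E$ to its fibre $E$ splits. Composing a splitting with restriction to other fibres gives homomorphisms $E\to E_i$ for large $i$. They are left multiplication by elements $a_i\in D$, and $a_i\to1$ in a fixed finite-dimensional $k_v$-subspace of $D$.

Since $a_iE\subseteq E_i$ on $\Spec B_v$, the function $u_i=\Nrd(a_i)\,g/g_i$ lies in $B_v$. Its poles above $Z$ have bounded order, so the $u_i$ lie in a fixed finite-dimensional space. As $u_ig_i\to g$ and $g_i\to g\neq0$, we have $u_i\to1$. By Lemma~\ref{lem:open}, $g_i$ has the same class as $g$ for all large $i$. This is a contradiction.
\end{proof}

\section{Divisors of reduced norms}

We are now ready to prove Theorem~\ref{thm:norms}. Let $\alpha$ be the class of $A$ and $n$ its degree. Choose $k$ by Proposition~\ref{prop:tame}, and choose a frame for $\alpha$ such that $\Spec R[\delta^{-1}]$ is an open subset of $U$. Shrinking $U$ enlarges $\cN_U$, so we may assume that $U=\Spec R[\delta^{-1}]$.

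Let $\Lambda_B$ be a maximal $B$-order in $A$, and $J_B$ the intersection of its maximal ideals containing $\delta$. After enlarging $S$, these spread out to an $R$-order $\Lambda$ and an ideal $J$ with the following properties.
\begin{enumerate}
\item $\Lambda$ is projective over $R$, and $\Lambda[\delta^{-1}]$ is Azumaya.
\item $J$ is invertible, contains $\delta$, and is nilpotent modulo $\delta$.
\item $\Lambda/J$ is a maximal $\fo$-order in a semisimple $k$-algebra.
\item There is a $\tau\in\Lambda$ with $\Trd\tau\equiv1\pmod\delta$.
\end{enumerate}
The set $S$ is now fixed. A simple $\Lambda$-module is a module over either $\Lambda[\delta^{-1}]$ or the hereditary ring $\Lambda/J$. In both cases it has projective dimension at most two over $\Lambda$. So $\Lambda$ has global dimension at most two. As $\Lambda$ is maximal in codimension one, a $\Lambda$-lattice which is reflexive over $R$ equals its double dual over $\Lambda$. It is therefore a second syzygy, and hence projective.

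Let $\cN_0\subseteq\cN_U$ be the subgroup of functions whose orders at $Z$ and at the zeros of $\delta$ are divisible by $n$. It has finite index.

\begin{lemma}\label{lem:JZ}
The image of $\cN_0$ in $K^\times/N(\alpha)(1+\delta R')$ is finite.
\end{lemma}

\begin{proof}
For $\lambda\in\cN_0$, choose a reflexive right $\Lambda$-lattice $E_\lambda\subset A$ which is generated at each height one prime $\fp$ of $R$ by an element whose reduced norm has order $\ord_\fp\lambda$. It is projective. So $E_\lambda/E_\lambda J$ is a $\Lambda/J$-lattice with generic fibre isomorphic to $\Lambda_B/J_B$. By the Jordan--Zassenhaus theorem \cite[\S 26]{Rei}, there are only finitely many such lattices up to isomorphism.

Suppose that $\lambda$ and $\lambda'$ give isomorphic lattices. By projectivity, an isomorphism lifts to a map $E_{\lambda'}\to E_\lambda$, which is left multiplication by some $a\in A$. By Nakayama's lemma, it becomes an isomorphism over $R'$. Hence $\Nrd(a)\lambda'/\lambda$ is a unit of $R'$. This shows that $\cN_0$ has finite image in $K^\times/N(\alpha)R'^\times$.

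It remains to show that reduced norms of units of $\Lambda\otimes_RR'$ have finite index in $R'^\times/(1+\delta R')=(R/\delta)^\times$. The unit group of $(R/\delta)_{\mathrm{red}}$ is finitely generated, and $n$-th powers are reduced norms. By (4) and Hensel's lemma, every unipotent element of $R/\delta$ has the form $\Nrd(1+\varepsilon\tau)$ with $\varepsilon$ nilpotent. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:norms}]
We have $\cN_0\subseteq\cN_v$ for every $v$. By Proposition~\ref{prop:local} and Lemma~\ref{lem:JZ}, there is a subgroup of finite index in $\cN_0$ whose elements lie in $N(\alpha)(1+\delta R')$ and are reduced norms over $K_v$ for all $v\in S$. After multiplication by an element of $N(\alpha)$, each of them satisfies the hypotheses of Proposition~\ref{prop:move} with $\gamma=\alpha$. So this subgroup lies in $N(\alpha)N^{\mathrm{lt}}(\alpha)$, which is $N(\alpha)$ by Theorem~\ref{thm:surjective}.
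\end{proof}

\section{Grothendieck groups}

In this last section, we deduce Theorem~\ref{thm:main}. We use two commutative finiteness theorems for a regular affine surface $U$ of finite type over $\bZ$. The first is that $\Pic U$ is finitely generated \cite{Roq}. The second is that the group $CH_0^+(U)$, of zero-cycles modulo divisors of totally positive functions on curves, is finitely generated. In positive characteristic this is the usual Chow group, and the result is in \cite{KS}. In characteristic zero, let $X$ be a regular projective model containing $U$. Then $CH_0^+(U)$ is a discrete quotient of the class group $C_X$ of \cite{KeS}. The quotient of $C_X$ by its identity component is $\pi_1^{\mathrm{ab}}(X)$ by \cite{KeS}, and this is finite by \cite{KL}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use induction on the dimension. By d\'evissage, $G_0(\Lambda)$ is generated by the images of the groups $G_0(\Lambda/\mathfrak q)$ for the finitely many minimal primes $\mathfrak q$. So we may assume that $\Lambda$ is prime. For any non-zero central element $h$, there is an exact sequence
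\[
G_0(\Lambda/h\Lambda)\to G_0(\Lambda)\to G_0(\Lambda[h^{-1}])\to0,
\]
whose first term is finitely generated by induction. By the theorems of Artin--Procesi and Artin--Tate \cite[Chapter 13]{MR}, we may therefore assume that $\Lambda$ is Azumaya, say of degree $n$, over a finitely generated domain $O$. We may also assume that $U=\Spec O$ is regular. The result is clear in dimension zero and follows from the Jordan--Zassenhaus theorem in dimension one. So let $\dim U=2$, and let $A$ be the generic fibre of $\Lambda$.

Let $F^i\subseteq G_0(\Lambda)$ be generated by the modules supported in codimension at least $i$. Then $G_0(\Lambda)/F^1=\bZ$.

At a closed point of $U$, the fibre of $\Lambda$ is a matrix algebra over a finite field. So $F^2$ is a quotient of the group of zero-cycles. Let $\fp$ be a height one prime and $b$ a regular element of $\bar\Lambda=\Lambda/\fp\Lambda$. The module $\bar\Lambda/b\bar\Lambda$ has class zero, and its zero-cycle is the divisor of $\Nrd b$ on $\Spec O/\fp$. By the Hasse--Schilling theorem \cite[\S 33]{Rei}, every totally positive element of the global field $\kappa(\fp)$ is a reduced norm. Hence $F^2$ is a quotient of $CH_0^+(U)$, and is finitely generated.

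Let $d_\fp$ be the index of $\Lambda\otimes\kappa(\fp)$, so that $\ord_\fp(\Nrd A^\times)=d_\fp\bZ$. To a torsion $\Lambda$-module we assign the divisor $\sum l_\fp d_\fp\,\fp$, where $l_\fp$ is its length over $\Lambda_\fp$. This divisor determines its class in $F^1/F^2$. For a regular element $a\in\Lambda$, the module $\Lambda/a\Lambda$ has class zero and divisor $\dv\Nrd a$. Hence $F^1/F^2$ is a quotient of
\[
\Big(\bigoplus_\fp d_\fp\bZ\,\fp\Big)\Big/\dv\Nrd A^\times.
\]
This group maps to $\Pic U$, and the kernel is a quotient of $\cN_U/\Nrd A^\times$. It is therefore finitely generated by Theorem~\ref{thm:norms}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
In both parts, the localisation sequence for $G_0$ and noetherian induction allow us to replace the base by any non-empty open subset of its reduction.

In (1), we have $K_0(Y)=G_0(Y)$, and so may assume that the base is regular and affine. If $Y$ corresponds to an Azumaya algebra $\Lambda$ of degree $n$, then $K_0(Y)=\bigoplus_{i=0}^{n-1}K_0(\Lambda^{\otimes i})$ by \cite[\S 8]{Qui}.

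In (2), we may assume that $\mathcal X=[\Spec O/G]$ for a finite group $G$ \cite[\S 6]{LMB}. Coherent $\mathcal A$-modules are then the finitely generated modules over a skew group ring, which is a finite module over the finitely generated ring $O^G$. In each case Theorem~\ref{thm:main} applies.
\end{proof}

\begin{thebibliography}{CRR}

\bibitem[Alb]{Alb} A.~A. Albert, \emph{Structure of algebras}, Amer. Math. Soc. Colloq. Publ. 24, 1939.

\bibitem[Bas]{Bas} H.~Bass, \emph{Some problems in ``classical'' algebraic $K$-theory}, Algebraic $K$-theory II, Lecture Notes in Math. 342, Springer, 1973.

\bibitem[Blo]{Blo} S.~Bloch, \emph{Algebraic $K$-theory and classfield theory for arithmetic surfaces}, Ann. of Math. 114 (1981).

\bibitem[CRR]{CRR} V.~I. Chernousov, A.~S. Rapinchuk and I.~A. Rapinchuk, \emph{Spinor groups with good reduction}, Compos. Math. 155 (2019), arXiv:1707.08062.

\bibitem[Fro]{Fro} E.~Frossard, \emph{Groupe de Chow de dimension z\'ero des fibrations en vari\'et\'es de Severi--Brauer}, Compos. Math. 110 (1998).

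\bibitem[Gil]{Gil} P.~Gille, \emph{Invariants cohomologiques de Rost en caract\'eristique positive}, $K$-Theory 21 (2000).

\bibitem[Gro]{Gro} A.~Grothendieck, \emph{Le groupe de Brauer III}, Dix expos\'es sur la cohomologie des sch\'emas, North-Holland, 1968.

\bibitem[GS]{GS} P.~Gille and T.~Szamuely, \emph{Central simple algebras and Galois cohomology}, 2nd ed., Cambridge Univ. Press, 2017.

\bibitem[HW]{HW} R.~Hazrat and A.~R. Wadsworth, \emph{$SK_1$ of graded division algebras}, Israel J. Math. 183 (2011).

\bibitem[JW]{JW} B.~Jacob and A.~Wadsworth, \emph{Division algebras over Henselian fields}, J. Algebra 128 (1990).

\bibitem[Kat]{Kat} K.~Kato, \emph{A Hasse principle for two dimensional global fields}, J. Reine Angew. Math. 366 (1986).

\bibitem[KeS]{KeS} M.~Kerz and A.~Schmidt, \emph{Covering data and higher dimensional global class field theory}, J. Number Theory 129 (2009).

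\bibitem[KL]{KL} N.~M. Katz and S.~Lang, \emph{Finiteness theorems in geometric classfield theory}, Enseign. Math. 27 (1981).

\bibitem[KS]{KS} K.~Kato and S.~Saito, \emph{Unramified class field theory of arithmetical surfaces}, Ann. of Math. 118 (1983).

\bibitem[LMB]{LMB} G.~Laumon and L.~Moret-Bailly, \emph{Champs alg\'ebriques}, Springer, 2000.

\bibitem[MR]{MR} J.~C. McConnell and J.~C. Robson, \emph{Noncommutative Noetherian rings}, Grad. Stud. Math. 30, Amer. Math. Soc., 2001.

\bibitem[MS]{MS} A.~S. Merkurjev and A.~A. Suslin, \emph{$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982).

\bibitem[Pla]{Pla} V.~P. Platonov, \emph{The Tannaka--Artin problem and reduced $K$-theory}, Izv. Akad. Nauk SSSR Ser. Mat. 40 (1976).

\bibitem[Poo]{Poo} B.~Poonen, \emph{Bertini theorems over finite fields}, Ann. of Math. 160 (2004).

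\bibitem[PPS]{PPS} R.~Parimala, R.~Preeti and V.~Suresh, \emph{Local-global principle for reduced norms over function fields of $p$-adic curves}, Compos. Math. 154 (2018), arXiv:1605.04728.

\bibitem[PS]{PS} R.~Parimala and V.~Suresh, \emph{Rost injectivity for classical groups over function fields of curves over local fields}, arXiv:2410.15598.

\bibitem[Qui]{Qui} D.~Quillen, \emph{Higher algebraic $K$-theory I}, Lecture Notes in Math. 341, Springer, 1973.

\bibitem[Rei]{Rei} I.~Reiner, \emph{Maximal orders}, Academic Press, 1975.

\bibitem[Roq]{Roq} P.~Roquette, \emph{Einheiten und Divisorklassen in endlich erzeugbaren K\"orpern}, Jber. Deutsch. Math.-Verein. 60 (1957).

\bibitem[Sal]{Sal} P.~Salberger, \emph{Galois descent and class groups of orders}, Orders and their applications, Lecture Notes in Math. 1142, Springer, 1985.

\bibitem[Sus]{Sus} A.~A. Suslin, \emph{Algebraic $K$-theory and the norm-residue homomorphism}, J. Soviet Math. 30 (1985).

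\bibitem[Wit]{Wit} E.~Witt, \emph{Zerlegung reeller algebraischer Funktionen in Quadrate. Schiefk\"orper \"uber reellem Funktionenk\"orper}, J. Reine Angew. Math. 171 (1934).

\end{thebibliography}

\end{document}
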